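\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1in]{geometry}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\re}{\mathrm{e}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\AP}{\mathrm{AP}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{Widom's trace formula for rough and fractal regions via geometry-conforming scaling relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
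We prove two-term trace asymptotics, as $L\to\infty$, for the operator that localises a function on $\R^n$, $n\ge2$, to a set $\Omega$ in space and to a set $L\Gamma$ in frequency, allowing both boundaries to be rough. We first treat measurable sets, and show that the second term is determined by the small-scale behaviour of their multi-point covariograms. It follows that Widom's formula, with constant symbol, holds for every pair of bounded sets of finite perimeter. We then turn to self-similar sets, for which exact meshing by copies of the set gives a closed system of scaling relations for the covariograms. The second term is then of order $L^d$, where $d$ is the larger of the two boundary dimensions, or $L^d\log L$ if the dimensions agree. Its coefficient is an almost periodic function of $\log L$, which is constant for non-lattice snowflakes but need not be for the Koch Snowflake. The results apply to the entanglement entropy of free fermions, and remove the logarithmic gap in the bounds of Gioev and Klich for fractal boundaries.
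\end{abstract}

\section{Introduction}\label{s:intro}

How well a function can be concentrated in a bounded set $\Omega\subset\R^n$, when its Fourier transform is supported in the dilate $L\Gamma$ of another bounded set, is a classical question in harmonic analysis. The answer is encoded in the eigenvalues $\tau_j\in[0,1]$ of the \emph{concentration operator}
\[
T_L:=\chi_\Omega(x)\,\chi_\Gamma(D/L)\,\chi_\Omega(x),\qquad D=-\ri\nabla .
\]
The same operator describes the ground state of a free Fermi gas with Fermi sea $\Gamma$, observed in the region $L\Omega$. There $\tr f(T_L)$ is the variance of the particle number if $f(t)=t(1-t)$, and the entanglement entropy if $f(t)=-t\log t-(1-t)\log(1-t)$.

For $f(0)=f(1)=0$ and smooth boundaries, Widom \cite{Widom} conjectured that
\begin{equation}\label{e:Widom}
\tr f(T_L)=\big(\mathcal W+o(1)\big)\,L^{n-1}\log L,\qquad
\mathcal W=\frac{1}{(2\pi)^{n+1}}\int_0^1\frac{f(t)\,\rd t}{t(1-t)}\int_{\partial\Omega}\int_{\partial\Gamma}|\nu_\Omega\cdot\nu_\Gamma|,
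\end{equation}
where $\nu_\Omega$ and $\nu_\Gamma$ are the unit normals. The case $n=1$ is due to Landau and Widom \cite{LW}. Sobolev proved the conjecture for smooth \cite{Sob1} and piecewise smooth \cite{Sob2} domains, and Leschke, Sobolev and Spitzer \cite{LSS} extended it to the entropy. Recent work on rougher sets \cite{MRS,KL} bounds the number of eigenvalues away from $0$ and $1$, and gives asymptotics when one of the sets is a finite union of parallelepipeds. We know of no proof of \eqref{e:Widom} for two general Lipschitz domains.

Fractal boundaries were considered by Gioev \cite{Gioev} and by Gioev and Klich \cite{GK}. They assumed that $|\Omega\setminus(\Omega+y)|\asymp|y|^{n-d_\Omega}$ for small $y$, and likewise for $\Gamma$, and showed that the variance has order
\begin{equation}\label{e:N}
\cN(L):=\begin{cases}L^{\max(d_\Omega,d_\Gamma)},&d_\Omega\ne d_\Gamma,\\ L^{d_\Omega}\log L,&d_\Omega=d_\Gamma.\end{cases}
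\end{equation}
For the entropy they obtained a lower bound of order $\cN(L)$ and an upper bound of order $\cN(L)\log L$. This left open both the true order and the question of what replaces \eqref{e:Widom} when there are no normals.

In this paper we show that the true order is $\cN(L)$, and that for self-similar sets
\begin{equation}\label{e:Main}
\tr f(T_L)=\big(A_f(\log L)+o(1)\big)\,\cN(L),
\end{equation}
with $A_f$ almost periodic. The same argument gives \eqref{e:Widom} for all bounded sets of finite perimeter, the natural class on which $\mathcal W$ is defined.

Our treatment of fractals is based on the geometry-conforming approach of Bannister, Hewett and Gibbs \cite{BHG}, developed for the numerical solution of scattering problems. They mesh a fractal inhomogeneity exactly, by small copies of itself. Following \cite{GHM}, they then reduce all singular integrals over the mesh to finitely many canonical ones, which satisfy a linear system. We apply this idea to the $2p$-fold oscillatory integral $\tr T_L^p$. This depends on each set only through its $p$-point covariogram, and for the covariogram the mesh yields an exact finite linear system. The difficulty is that covariograms are far too rough for stationary phase. Our main analytical step is to show that, even so, the length scale $r$ of $\Omega$ interacts appreciably only with the scale $1/(Lr)$ of $\Gamma$.

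The material is arranged as follows. In \S\ref{s:Form} we introduce covariograms and a class of admissible sets. In \S\ref{s:Abs} we work with measurable sets and make no use of self-similarity. We prove \eqref{e:Main} for admissible sets in Theorem \ref{t:Main}, our main result, and deduce \eqref{e:Widom} for sets of finite perimeter in Theorem \ref{t:FP}. In \S\ref{s:IFS} we prove admissibility for two classes of self-similar sets, and show that $A_f$ cannot in general be replaced by a constant. In \S\ref{s:Ex} we apply the theory to the three examples of \cite{BHG} and to non-lattice snowflakes. Three geometrical lemmas are deferred to Appendix \ref{a:Geo}.

Several ingredients have a long history. The expression of traces through volumes of intersections of translates goes back to Kac and Widom (see \cite{Roc}), and Gioev used it for $p=2$. The linear system of \S\ref{s:Can} is a multi-point version of the transition operator of wavelet theory \cite{Vil}. The argument of \S\ref{s:Ren} is a renewal argument of Choquet--Deny type, in the spirit of \cite{Gat}. An isotropic quantity related to the two-point covariogram was recently studied for self-similar boundaries by Hu and Xi \cite{HX}. We do not treat the variable symbols allowed in Widom's original conjecture, and in the fractal case we obtain $A_f$ as a limit of integrals rather than in closed form.

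\section{Problem formulation and admissible sets}\label{s:Form}

Throughout, $n\ge2$, the sets $\Omega,\Gamma,E\subset\R^n$ are bounded and measurable with positive measure, $L\ge2$ and $h:=1/L$. We write $Q:=\chi_\Omega(x)$ and $P:=\chi_\Gamma(hD)$, so that $T_L=QPQ$ and $\tr T_L=(2\pi h)^{-n}|\Omega||\Gamma|$. The operators $QPQ$ and $PQP$ have the same non-zero eigenvalues. Applying the Fourier transform, a dilation and complex conjugation, we see that these eigenvalues are unchanged when $\Omega$ and $\Gamma$ are interchanged. Schatten (quasi-)norms are denoted by $\|\cdot\|_{S_q}$. For $\alpha>0$, $\cF_\alpha$ denotes the set of $f\in C[0,1]$ with $|f(t)|\le C(t(1-t))^\alpha$. The entropy function belongs to $\cF_\alpha$ for every $\alpha<1$.

For a subgroup $\cM\subset\R$, let $\AP(\cM)$ be the uniform closure of the trigonometric polynomials on $\R$ with frequencies in $\cM$. Thus $\AP(\{0\})$ consists of the constants, and $\AP(\R)$ of all almost periodic functions. An almost periodic function $A$ satisfies $\sup|A|=\limsup_{t\to\infty}|A(t)|$, and this gives the following closure property.

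\begin{lemma}[Closure]\label{l:Clos}
Suppose that for every $\eps>0$ there is $A_\eps\in\AP(\cM)$ with $\limsup_{t\to\infty}|F(t)-A_\eps(t)|\le\eps$. Then $F=A+o(1)$ for a unique $A\in\AP(\cM)$.
\end{lemma}
\begin{proof}
We have $\sup|A_\eps-A_{\eps'}|\le\eps+\eps'$, so $A_\eps$ converges uniformly as $\eps\to0$. Uniqueness follows in the same way.
\end{proof}

\begin{definition}[Covariograms]
Let $p\ge2$ and $m:=n(p-1)$. For $z=(z_1,\dots,z_{p-1})\in\R^m$ we set
\[
c_E(z):=|\{x\in E:\ x+z_j\notin E\text{ for some }j\}|.
\]
In particular, for $y\in\R^n$ we have $2c_E(y)=\|\chi_E(\cdot+y)-\chi_E\|_{L^1}$.
\end{definition}

\begin{definition}[Admissible set]\label{d:Adm}
Let $d\in[n-1,n)$, and put $c_E^r(z):=r^{d-n}c_E(rz)$ for $r>0$. We say that $E$
\begin{itemize}
\item satisfies $(R_d)$ if $c_E(y)\le C|y|^{n-d}$ for all $y\in\R^n$;
\item is \emph{non-degenerate} if, in addition, $c_E(y)\ge c|y|^{n-d}$ for some $c>0$ and all small $y$;
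\item satisfies $(M_d)$ if $|\{x:\dist(x,\partial E)<r\}|\le Cr^{n-d}$ for $0<r\le1$;
\item is \emph{admissible}, with dimension $d$ and frequency group $\cM_E$, if it satisfies $(R_d)$ and, for every $p\ge2$ and $z\in\R^m$, there is $H_E(\cdot,z)\in\AP(\cM_E)$ such that
\[
c_E^r(z)-H_E(\log(1/r),z)\to0,\qquad r\to0 .
\]
\end{itemize}
\end{definition}

Clearly $(M_d)$ implies $(R_d)$. Since $|c_E(z)-c_E(z')|\le2\sum_jc_E(z_j-z_j')$, condition $(R_d)$ gives
\begin{equation}\label{e:Hol}
c_E^r(0)=0,\qquad |c_E^r(z)-c_E^r(z')|\le C|z-z'|^{n-d},\qquad r>0 .
\end{equation}
By almost periodicity, $H_E(t,\cdot)$ satisfies \eqref{e:Hol} for every $t$. In particular the convergence in Definition \ref{d:Adm} is locally uniform in $z$.

\section{Abstract asymptotic analysis}\label{s:Abs}

In this section $\Omega$ satisfies $(R_{d_\Omega})$ and $\Gamma$ satisfies $(R_{d_\Gamma})$. By symmetry we may and do assume that $d_\Omega\ge d_\Gamma$. We put $\beta:=n-d_\Omega$ and $\gamma:=n-d_\Gamma$, so that $0<\beta\le\gamma\le1$.

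\subsection{Separation of scales}\label{s:Sep}

Fix an even Schwartz function $\psi\ge0$ with $\int\psi=1$, such that $\varphi(x):=\int\psi(\eta)\re^{\ri x\cdot\eta}\,\rd\eta$ is supported in the unit ball. With $\psi_s:=s^{-n}\psi(\cdot/s)$, let
\[
a:=\chi_\Omega,\qquad b:=\chi_\Gamma,\qquad a_s:=a*\psi_s,\qquad b_\sigma:=b*\psi_\sigma,\qquad \dot b_\sigma:=\sigma\partial_\sigma b_\sigma .
\]
Then $0\le a_s,b_\sigma\le1$. Also $\dot b_\sigma$ is the convolution of $b$ with a rescaled Schwartz function of mean zero. Hence, for all $s,\sigma>0$,
\begin{equation}\label{e:L1}
\|a-a_s\|_{L^1}\le Cs^\beta,\qquad \|b-b_\sigma\|_{L^1}+\|\dot b_\sigma\|_{L^1}\le C\sigma^\gamma .
\end{equation}
If $k$ is the convolution kernel of $P$, then $B_\sigma:=b_\sigma(hD)$ has kernel $k_\sigma(x)=k(x)\varphi(x/r)$, where
\[
r:=h/\sigma .
\]
So $B_\sigma$ is an $L^2$ contraction whose kernel is supported in $|x|\le r$.

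Fix $p\ge2$ and adopt the convention $z_0=z_p=0$. For $u\in L^1\cap L^\infty$, writing the trace as an integral of kernels gives
\begin{equation}\label{e:Tr}
\tr(uB_\sigma)^p=\int_{\R^m}K_u\,\Pi_\sigma,\qquad
K_u(z):=\int\prod_{j=0}^{p-1}u(x+z_j)\,\rd x,\qquad
\Pi_\sigma(z):=\prod_{j=0}^{p-1}k_\sigma(z_j-z_{j+1}).
\end{equation}
Here $K_a=|\Omega|-c_\Omega$ and $\int\Pi_\sigma=(2\pi h)^{-n}\int b_\sigma^p$. We study $\tr(T_L^p-T_L)$ through its smoothed version
\begin{equation}\label{e:Psi}
\Psi(\sigma):=\tr(aB_\sigma)^p-|\Omega|\int\Pi_\sigma=-\int_{\R^m}c_\Omega\,\Pi_\sigma .
\end{equation}

The next lemma will show that $\Psi'(\sigma)$ is insensitive to the details of $\Omega$ on scales much finer than $r$. In this subsection, constants depend only on $n$, $p$, $\beta$, $\gamma$ and the constants in $(R_{d_\Omega})$ and $(R_{d_\Gamma})$.

\begin{lemma}[Plane waves avoid thin layers]\label{l:Thin}
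There is $\eps>0$ with the following property. Let $M\ge1$, $s:=r/M$ and $|w|=|a-a_s|^{1/2}$. Let $X$ be a product of at most $2p$ factors, each equal to $a$, $a_s$ or $B_\sigma$. Then, for $e_\xi(x):=\re^{\ri x\cdot\xi/h}$,
\[
\|wXe_\xi\|_{L^2}^2\le CM^{-\eps}r^\beta,\qquad\xi\in\R^n .
\]
\end{lemma}
\begin{proof}
Let $\|u\|_*^2:=\sup_xr^{-n}\int_{B(x,r)}|u|^2$. Multiplication by a function bounded by $1$ does not increase $\|\cdot\|_*$. The operator $B_\sigma$ is bounded in this norm by a constant depending only on $n$, being an $L^2$ contraction of range $r$. If the Fourier transform of $u$ is supported in a ball of radius $R/r$, with $R\ge1$, then
\begin{equation}\label{e:Bern}
\|u\|_{L^\infty}\le CR^{n/2}\|u\|_* .
\end{equation}
To see this, write $u$ as its convolution with a modulated Schwartz kernel of width $r/R$, and apply the Cauchy--Schwarz inequality on cubes of side $r$.

Number the multiplication factors of $X$ from the right by $i=1,\dots,l$. Put $\vartheta:=\beta/(2n)$, $M_0:=1$ and $M_i:=M^{\vartheta^{l+1-i}}$ for $1\le i\le l+1$. Then $M_{l+1}=M$ and $M_i^n\le M_{i+1}^{\beta/2}$. For $i=1,\dots,l$ in turn, we replace the $i$th multiplication factor by $a_{r/M_i}$, whose Fourier transform is supported in the ball of radius $M_i/r$.

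After $i$ replacements, let $u_i$ be the function to which the next multiplication factor is applied (this factor being $w$ if $i=l$). Then $\|u_i\|_*\le C$, and the Fourier transform of $u_i$ is supported in the ball of radius $2pM_i/r$ about $\xi/h$. By \eqref{e:Bern}, $\|u_i\|_{L^\infty}^2\le CM_i^n$. By \eqref{e:L1}, the next replacement changes the factor by a function with squared $L^2$ norm at most $C(r/M_{i+1})^\beta$. All factors further to the left, including $w$, are $L^2$ contractions. So this replacement changes $wXe_\xi$ by a function with squared $L^2$ norm at most
\[
Cr^\beta M_{i+1}^{-\beta}M_i^n\le Cr^\beta M_1^{-\beta/2}.
\]
The final function $wu_l$ obeys the same bound, since $\|w\|_{L^2}^2\le C(r/M)^\beta$. The claim follows with $\eps=\beta\vartheta^{2p}/2$.
\end{proof}

\begin{proposition}[Contribution of one scale]\label{p:One}
For each $M\ge1$ there is a Schwartz function $W_M$ on $\R^m\times\R^m$, independent of $\Omega$, $\Gamma$, $h$ and $\sigma$, such that the form $J_M(u,v):=\iint u(z)v(\zeta)W_M(z,\zeta)\,\rd z\,\rd\zeta$ satisfies
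\begin{equation}\label{e:One}
\big|\sigma\Psi'(\sigma)-h^{-n}r^\beta\sigma^\gamma J_M(c_\Omega^r,c_\Gamma^\sigma)\big|\le CM^{-\eps}h^{-n}r^\beta\sigma^\gamma,\qquad\sigma>0 .
\end{equation}
In particular, $|\sigma\Psi'(\sigma)|\le Ch^{-n}r^\beta\sigma^\gamma$.
\end{proposition}
\begin{proof}
For $s>0$ let $\Psi_s(\sigma):=\tr(a_sB_\sigma)^p-|\Omega|\int\Pi_\sigma$. We differentiate with $s$ fixed, and then set $s=r/M$.

We first compare $\Psi'$ with $\Psi_s'$. We have
\[
\sigma\partial_\sigma\tr(uB_\sigma)^p=p\tr\big(\dot b_\sigma(hD)\,u(B_\sigma u)^{p-1}\big).
\]
Telescoping shows that $\sigma(\Psi'-\Psi_s')$ is a sum of $p$ terms $p\tr\big(\dot b_\sigma(hD)X(a-a_s)Y\big)$, with $X$ and $Y$ as in Lemma \ref{l:Thin}. Factorise $\dot b_\sigma=g_1g_2$ and $a-a_s=w_1w_2$, where $|g_1|=|g_2|$ and $|w_1|=|w_2|$. Each trace is then at most
\[
\|\overline{w_1}X^*\overline{g_2}(hD)\|_{S_2}\,\|w_2Yg_1(hD)\|_{S_2}
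\]
in modulus. Composing with the inverse Fourier transform, we find that
\[
\|w_2Yg_1(hD)\|_{S_2}^2=(2\pi h)^{-n}\int|g_1(\xi)|^2\,\|w_2Ye_\xi\|_{L^2}^2\,\rd\xi\le CM^{-\eps}h^{-n}r^\beta\sigma^\gamma,
\]
by Lemma \ref{l:Thin} and \eqref{e:L1}. The other factor is bounded in the same way. So $|\sigma(\Psi'-\Psi_s')|$ is bounded by the right-hand side of \eqref{e:One}.

We now compute $\Psi_s'$. Let $\kappa(z):=\int\psi(y)\prod_{j=1}^{p-1}\psi(y+z_j)\,\rd y$, a Schwartz probability density on $\R^m$, and let $\kappa_s:=s^{-m}\kappa(\cdot/s)$. Then $K_{a_s}=K_a*\kappa_s$, so that $\Psi_s(\sigma)=-\int(c_\Omega*\kappa_s)\Pi_\sigma$. Inserting the Fourier representation of each factor $k$ gives
\[
\Pi_\sigma(z)=\frac{\varphi_p(z/r)}{(2\pi h)^{np}}\int_{\R^m}K_b(\zeta)\,\re^{\ri[z,\zeta]/h}\,\rd\zeta,\qquad
[z,\zeta]:=\sum_{j=1}^{p-1}z_j\cdot(\zeta_j-\zeta_{j-1}).
\]
Here $\zeta_0:=0$, the bilinear form $[\cdot,\cdot]$ is non-degenerate, and $\varphi_p(z):=\prod_{j=0}^{p-1}\varphi(z_j-z_{j+1})$ belongs to $C^\infty_{\rm comp}(\R^m)$. Applying $\sigma\partial_\sigma$ replaces $\varphi_p$ by $\Theta(z):=z\cdot\nabla\varphi_p(z)$. Rescaling $z$ by $r$ and $\zeta$ by $\sigma$, and using $r\sigma=h$, we obtain
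\[
\sigma\Psi_s'(\sigma)=-\frac{h^{-n}r^\beta}{(2\pi)^{np}}\int K_b(\sigma\zeta)\,U(\zeta)\,\rd\zeta,\qquad
U(\zeta):=\int\Theta(w)\,(c_\Omega^r*\kappa_{1/M})(w)\,\re^{\ri[w,\zeta]}\,\rd w .
\]
The function $U$ is Schwartz, and $\int U=0$ because $\Theta(0)=0$. We may therefore replace $K_b=|\Gamma|-c_\Gamma$ by $-c_\Gamma$. This gives $\sigma\Psi_s'(\sigma)=h^{-n}r^\beta\sigma^\gamma J_M(c_\Omega^r,c_\Gamma^\sigma)$, with
\[
W_M(z,\zeta):=(2\pi)^{-np}\int\Theta(w)\,\kappa_{1/M}(w-z)\,\re^{\ri[w,\zeta]}\,\rd w .
\]
This is a partial Fourier transform of a Schwartz function, and so is Schwartz. The final claim follows from \eqref{e:One} with $M=1$, and \eqref{e:Hol}.
\end{proof}

\subsection{Polynomial test functions}

\begin{proposition}[Asymptotics of moments]\label{p:Poly}
Let $\Omega$ be admissible. If $d_\Omega>d_\Gamma$, let $\cM:=\cM_\Omega$. If $d_\Omega=d_\Gamma$, let $\Gamma$ also be admissible and let $\cM:=\cM_\Omega\cap\cM_\Gamma$. Then for each $p\ge2$ there is $A_p\in\AP(\cM)$ such that
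\[
\tr(T_L^p-T_L)=\big(A_p(\log L)+o(1)\big)\,\cN(L).
\]
If $d_\Omega=d_\Gamma$ and $H_\Omega$, $H_\Gamma$ do not depend on $t$, then $A_p$ is a constant and, with $C$ as in \eqref{e:One},
\begin{equation}\label{e:Ap}
|A_p+J_M(H_\Omega,H_\Gamma)|\le CM^{-\eps},\qquad M\ge1 .
\end{equation}
\end{proposition}
\begin{proof}
We have $\|Q(P-B_\sigma)Q\|_{S_1}\le(2\pi h)^{-n}|\Omega|\,\|b-b_\sigma\|_{L^1}$ and $|\int(b^p-b_\sigma^p)|\le p\|b-b_\sigma\|_{L^1}$. Taking $\sigma=h$ and telescoping gives
\begin{equation}\label{e:End1}
|\tr(T_L^p-T_L)-\Psi(h)|\le CL^{d_\Gamma}.
\end{equation}
For fixed $\sigma$, the function $\pi_\sigma(z):=h^{np}\Pi_\sigma(hz)$ is smooth, compactly supported and independent of $h$. By \eqref{e:Psi},
\begin{equation}\label{e:End2}
L^{-d_\Omega}\Psi(\sigma)=-\int c_\Omega^h\,\pi_\sigma=-\int H_\Omega(\log L,z)\,\pi_\sigma(z)\,\rd z+o(1).
\end{equation}
By \eqref{e:Hol} the last integral is a uniform limit of Riemann sums. Hence it belongs to $\AP(\cM_\Omega)$ as a function of $\log L$.

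Suppose that $\beta<\gamma$. Proposition \ref{p:One} gives $|\sigma\Psi'(\sigma)|\le CL^{d_\Omega}\sigma^{\gamma-\beta}$. Integrating this and using \eqref{e:End1}, we get
\[
|\tr(T_L^p-T_L)-\Psi(\sigma)|\le CL^{d_\Omega}\sigma^{\gamma-\beta},\qquad h\le\sigma\le1 .
\]
The claim follows from \eqref{e:End2} and Lemma \ref{l:Clos} on letting $\sigma\to0$.

Suppose that $\beta=\gamma$, and put $\ell:=\log L$. We integrate \eqref{e:One} over $h\le\sigma\le1$, with $\sigma=\re^{-t}$ and hence $r=\re^{t-\ell}$. The end contributions \eqref{e:End1} and $\Psi(1)$ are $O(L^{d_\Omega})$. By dominated convergence, the rescaled covariograms may be replaced by $H_\Omega$ and $H_\Gamma$ with an error that is bounded and tends to zero as $\min(t,\ell-t)\to\infty$. Thus
\[
\limsup_{L\to\infty}\bigg|\frac{\tr(T_L^p-T_L)}{\cN(L)}+\frac1\ell\int_0^\ell J_M\big(H_\Omega(\ell-t,\cdot),H_\Gamma(t,\cdot)\big)\,\rd t\bigg|\le CM^{-\eps}.
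\]
This gives \eqref{e:Ap} once the existence of $A_p$ is known. Again by Riemann sums, $J_M(H_\Omega(t',\cdot),H_\Gamma(t,\cdot))$ is a uniform limit of linear combinations of the functions $\re^{\ri(\mu t'+\nu t)}$, with $\mu\in\cM_\Omega$ and $\nu\in\cM_\Gamma$. Now $\ell^{-1}\int_0^\ell\re^{\ri(\mu(\ell-t)+\nu t)}\,\rd t$ equals $\re^{\ri\mu\ell}$ if $\mu=\nu$, and tends to zero otherwise. Lemma \ref{l:Clos} completes the proof.
\end{proof}

\subsection{Eigenvalues near $0$ and $1$}

To pass to non-smooth $f$ we need Schatten estimates. We use the following standard fact. If $0<q\le2$ and an operator is the sum of blocks $A_i$ whose kernels are supported in disjoint product sets, then
\begin{equation}\label{e:Block}
\Big\|\sum_iA_i\Big\|_{S_q}^q\le\sum_i\|A_i\|_{S_q}^q .
\end{equation}
For $q\le1$ this is the $q$-triangle inequality, for $q=2$ it is orthogonality, and the remaining cases follow by complex interpolation.

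We also use an estimate of Birman and Solomyak \cite{BS}. If $u$ is supported in a cube $S$ of side $r$, and $R$ runs over a grid of cubes of side $\sigma=h/r$, then for $0<\alpha\le1$
\begin{equation}\label{e:BS}
\|u\,g(hD)\|_{S_{2\alpha}}^{2\alpha}\le C\Big(r^{-n}\int_S|u|^2\Big)^\alpha\sum_R\Big(\sigma^{-n}\int_R|g|^2\Big)^\alpha .
\end{equation}
Indeed, by \eqref{e:Block} we may consider a single $R$, and by translation and modulation we may centre $S$ and $R$ at the origin. Expanding $\re^{\ri x\cdot\xi/h}$ in monomials then gives a factorially convergent series of rank-one operators.

\begin{proposition}[Schatten estimate]\label{p:Sch}
Let $\alpha\in(d_\Omega/n,1]$. If $\Omega$ and $\Gamma$ satisfy $(M_{d_\Omega})$ and $(M_{d_\Gamma})$, let more generally $\alpha\in(0,1]$. Then
\[
\sum_j\big(\tau_j(1-\tau_j)\big)^\alpha\le C\cN(L).
\]
\end{proposition}
\begin{proof}
Since $T_L-T_L^2=QP(1-Q)PQ$, the sum equals $\|QP(1-Q)\|_{S_{2\alpha}}^{2\alpha}$. Define
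\[
\theta_E(x,r):=\frac{\min(|B(x,r)\cap E|,\,|B(x,r)\setminus E|)}{|B(x,r)|}.
\]
By Lemma \ref{l:Osc}, for $E=\Omega$ and $E=\Gamma$,
\begin{equation}\label{e:Theta}
\int\theta_E(x,r)^\alpha\,\rd x\le Cr^{n-d_E}(1+r)^n,\qquad r>0 .
\end{equation}

Let $R$ be a cube of side $\sigma\le2$. We have $|b-b_\sigma|^2(\xi)\le\int\psi_\sigma(\eta)|b(\xi)-b(\xi-\eta)|\,\rd\eta$, and $\iint_{B\times B}|b(\xi)-b(\xi')|\,\rd\xi\,\rd\xi'\le2\theta_\Gamma|B|^2$ for any ball $B$. Splitting the $\eta$ integral into dyadic annuli gives, for every $N$ and every $\xi_0\in R$,
\[
\sigma^{-n}\int_R|b-b_\sigma|^2\le C_N\sum_{i\ge1}2^{-iN}\theta_\Gamma(\xi_0,2^i\sqrt n\,\sigma).
\]
We raise this to the power $\alpha$, average over $\xi_0\in R$ and sum over $R$. With $N$ large, \eqref{e:Theta} gives
\begin{equation}\label{e:Gsum}
\sum_R\Big(\sigma^{-n}\int_R|b-b_\sigma|^2\Big)^\alpha\le C\sigma^{-d_\Gamma}.
\end{equation}

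After a translation, $\Omega$ lies in a dyadic cube $S_0$ of side $r_0\ge1$. Let $r_*\in(h/2,h]$ be a power of $2$. Call two dyadic cubes of equal size adjacent if their closures meet. We partition $S_0\times\R^n$ into
\begin{itemize}
\item[(i)] the set $S_0\times(\R^n\setminus3S_0)$;
\item[(ii)] products $S\times S'$ of non-adjacent cubes of side $r\in[r_*,r_0/2]$ with adjacent parents;
\item[(iii)] products $S\times S'$ of adjacent cubes of side $r=r_*$.
\end{itemize}
In case (i) put $r=r_0$. In cases (i) and (ii) the two factors are at distance at least $r$, so in the corresponding block of $QP(1-Q)$ we may replace $P$ by $(b-b_\sigma)(hD)$, with $\sigma=h/r$. By \eqref{e:BS} and \eqref{e:Gsum}, the block (i) contributes at most $CL^{d_\Gamma}$ to \eqref{e:Block}.

In cases (ii) and (iii) each $S$ has at most $6^n$ partners $S'$, and
\[
r^{-n}\min(|S\cap\Omega|,|S'\setminus\Omega|)\le C\theta_\Omega(x,4\sqrt n\,r),\qquad x\in S .
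\]
We apply \eqref{e:BS} to the block or its adjoint, taking for $u$ the characteristic function of the smaller of these two sets. By \eqref{e:Theta} and \eqref{e:Gsum}, the blocks (ii) of side $r$ contribute at most $Cr^{-d_\Omega}(Lr)^{d_\Gamma}$ in total. For the blocks (iii) we take $g=b$, which meets a bounded number of the cubes $R$, and obtain $CL^{d_\Omega}$. Summing over dyadic $r$ gives the result.
\end{proof}

\begin{corollary}[Order of the entropy]\label{c:Order}
Let $\Omega$ and $\Gamma$ be non-degenerate, let $\alpha$ be as in Proposition \ref{p:Sch}, and let $f\in\cF_\alpha$ satisfy $f(t)\ge c\,t(1-t)$ with $c>0$. Then $\tr f(T_L)\asymp\cN(L)$ for large $L$. In particular this holds for the entanglement entropy.
\end{corollary}
\begin{proof}
The upper bound is Proposition \ref{p:Sch}. The lower bound is due to Gioev \cite{Gioev}, and we recall the argument. We have
\begin{equation}\label{e:Var}
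\tr(T_L-T_L^2)=\int c_\Omega|k|^2=\frac{L^{d_\Omega}}{(2\pi)^{2n}}\int c_\Omega^h(w)\,|\widehat\chi_\Gamma(w)|^2\,\rd w
\ge cL^{d_\Omega}\int_{|w|<cL}|w|^\beta|\widehat\chi_\Gamma(w)|^2\,\rd w,
\end{equation}
where $\widehat\chi_\Gamma(w):=\int_\Gamma\re^{-\ri w\cdot\xi}\,\rd\xi$. This suffices if $\beta<\gamma$.

Let $\beta=\gamma$. By Plancherel's theorem, $\int|\re^{\ri y\cdot w}-1|^2|\widehat\chi_\Gamma(w)|^2\,\rd w\asymp|y|^\beta$ for small $y$. Averaging the upper bound over $|y|\le1/R$ gives $\int_{|w|>R}|\widehat\chi_\Gamma|^2\le CR^{-\beta}$. Hence, for $|y|=1/R$, the regions $|w|<R/K$ and $|w|>KR$ contribute at most $C(K^{\beta-2}+K^{-\beta})R^{-\beta}$ to the Plancherel integral. For a large fixed $K$ and all large $R$, it follows that $\int_{R/K<|w|<KR}|\widehat\chi_\Gamma|^2\ge cR^{-\beta}$. So the last integral in \eqref{e:Var} is at least $c\log L$.
\end{proof}

\subsection{Two-term asymptotics}

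\begin{theorem}[Trace asymptotics for admissible sets]\label{t:Main}
Let $\Omega$, $\Gamma$ and $\cM$ be as in Proposition \ref{p:Poly}, and let $f\in\cF_\alpha$ with $\alpha>d_\Omega/n$. If $\Omega$ and $\Gamma$ satisfy $(M_{d_\Omega})$ and $(M_{d_\Gamma})$, any $\alpha>0$ is allowed. Then \eqref{e:Main} holds for a unique $A_f\in\AP(\cM)$. If both sets are non-degenerate and $f(t)\ge c\,t(1-t)$ with $c>0$, then $\inf A_f>0$.
\end{theorem}
\begin{proof}
Choose $\alpha'<\min(\alpha,1)$ in the range of Proposition \ref{p:Sch}, and let $\delta>0$. There is a continuous $f_1$, with compact support in $(0,1)$, such that $|f-f_1|\le\delta(t(1-t))^{\alpha'}$. Approximating $f_1/(t(1-t))$ uniformly by polynomials, we find a polynomial $f_2$ with $f_2(0)=f_2(1)=0$ and $|f-f_2|\le2\delta(t(1-t))^{\alpha'}$. By Proposition \ref{p:Sch},
\[
|\tr f(T_L)-\tr f_2(T_L)|\le C\delta\cN(L).
\]
Since $f_2$ is a linear combination of the functions $t^p-t$, Proposition \ref{p:Poly} and Lemma \ref{l:Clos} give \eqref{e:Main}. Positivity follows from Corollary \ref{c:Order}.
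\end{proof}

\subsection{Application to sets of finite perimeter}

Condition $(R_{n-1})$ holds precisely when $E$ has finite perimeter, and then $2c_E(y)\le\mathrm{Per}(E)|y|$. Such a set is non-degenerate, because $c_E$ is subadditive on $\R^n$ and equals $|E|$ outside a bounded set. Let $S_E$ be the area measure of $E$, that is, the image of surface measure on the reduced boundary under the outer normal. We read the surface integral in \eqref{e:Widom} as $\iint|\nu\cdot\nu'|\,\rd S_\Omega(\nu)\,\rd S_\Gamma(\nu')$.

\begin{theorem}[Widom's formula for sets of finite perimeter]\label{t:FP}
Let $\Omega$ and $\Gamma$ have finite perimeter. Then \eqref{e:Widom} holds for every $f\in\cF_\alpha$ with $\alpha>1-1/n$, and in particular for the entanglement entropy. If both sets satisfy $(M_{n-1})$, as Lipschitz domains do, it holds for every $\alpha>0$. Moreover, for $\tau\in(0,1)$,
\[
\#\{j:\tau_j>\tau\}=\frac{L^n|\Omega||\Gamma|}{(2\pi)^n}+\frac{L^{n-1}\log L}{(2\pi)^{n+1}}\Big(\log\frac{1-\tau}{\tau}\iint|\nu\cdot\nu'|\,\rd S_\Omega\,\rd S_\Gamma+o(1)\Big).
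\]
\end{theorem}
\begin{proof}
Kiderlen and Rataj \cite{KR} proved that, for a set $A$ of finite perimeter and a finite set $Z\ni0$,
\[
\lim_{r\to0}r^{-1}|(A+rZ)\setminus A|=\int\max_{z\in Z}z\cdot\nu\,\rd S_A(\nu).
\]
We apply this with $Z=\{0,-z_1,\dots,-z_{p-1}\}$ to $A=B\setminus E$ and to $A=B$, where $B$ is a large ball, and subtract. This shows that a set $E$ of finite perimeter is admissible with $d=n-1$, $\cM_E=\{0\}$ and
\begin{equation}\label{e:HFP}
H_E(z)=\int\max(0,z_1\cdot\nu,\dots,z_{p-1}\cdot\nu)\,\rd S_E(\nu).
\end{equation}
So Theorem \ref{t:Main} applies, and it remains to identify the constants $A_p$.

The measure $S_E$ has centroid zero, by the divergence theorem. It is not concentrated on a great subsphere, since otherwise $\chi_E$ would be invariant in some direction. By Minkowski's existence theorem it is the area measure of a convex body. Approximating this body, we obtain convex domains $E_i$ with $C^\infty$ boundary such that $S_{E_i}\to S_E$ weakly (see \cite{Sch}). In particular their perimeters are bounded, so \eqref{e:Ap} holds for the pairs $(\Omega_i,\Gamma_i)$ with a constant independent of $i$. For fixed $M$, \eqref{e:HFP} gives $J_M(H_{\Omega_i},H_{\Gamma_i})\to J_M(H_\Omega,H_\Gamma)$. Hence $A_p(\Omega_i,\Gamma_i)\to A_p(\Omega,\Gamma)$.

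Sobolev's theorem \cite{Sob1} states that \eqref{e:Widom} holds for polynomials $f$ with $f(0)=f(1)=0$ when both domains are smooth. Since $\mathcal W$ is continuous under weak convergence of the area measures, \eqref{e:Widom} follows for $(\Omega,\Gamma)$ and $f(t)=t^p-t$. The approximation in the proof of Theorem \ref{t:Main} extends it to $\cF_\alpha$. For the last statement, bound $\chi_{(\tau,1]}(t)-t$ above and below by functions in $\cF_1$ that differ from it only near $\tau$.
\end{proof}

\section{Iterated function systems and $n$-attractors}\label{s:IFS}

We now verify admissibility for self-similar sets. In this section $\beta:=n-d$. A linear similarity $g=\rho A$, with $0<\rho<1$ and $A$ orthogonal, acts on $\R^m=(\R^n)^{p-1}$ componentwise. Almost periodicity will come from the following observation.

\begin{lemma}[Almost periodicity]\label{l:AP}
Let $Y$ be continuous on $\R^m\setminus\{0\}$, with $Y(gz)=\mu Y(z)$ for some $|\mu|=1$. Then $t\mapsto Y(\re^{-t}z)$ is almost periodic for each $z\ne0$.
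\end{lemma}
\begin{proof}
Every translate of this function has the form $t\mapsto\mu^kY(\re^{-t}z')$, with $k\in\Z$ and $\rho\le|z'|\le1$. By the scaling relation, $Y(\re^{-t}z')$ is continuous in $z'$ uniformly in $t$. So the translates are relatively compact in the supremum norm, which is Bochner's criterion.
\end{proof}

\subsection{Canonical interactions}\label{s:Can}

An $n$-attractor is the attractor of an iterated function system (IFS) of similarities that satisfies the open set condition and has dimension $n$ \cite{BHG}. The next definition describes sets whose geometry-conforming meshes have a lattice structure. It includes the three $n$-attractors studied in \cite{BHG} (see \S\ref{s:Ex}).

\begin{definition}[Refinable set]
We call $E$ \emph{refinable} if there are a lattice $\Lambda\subset\R^n$, a similarity $g=\rho A$ with $g^{-1}\Lambda\subset\Lambda$, and bounded measurable sets $E_1=E,E_2,\dots,E_J$ with the following property. Each $g^{-1}E_i$ is, up to null sets, a finite disjoint union of translates $E_j+u$ with $u\in\Lambda$.
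\end{definition}

\begin{theorem}[Admissibility of refinable sets]\label{t:Ref}
A refinable set satisfying $(R_d)$ is admissible with dimension $d$.
\end{theorem}
\begin{proof}
For $\mathbf i=(i_0,\dots,i_{p-1})$ and $\mathbf v\in\Lambda^{p-1}$, define the \emph{canonical interactions}
\[
I_{\mathbf i,\mathbf v}(z):=\int\chi_{E_{i_0}}(x)\prod_{l=1}^{p-1}\chi_{E_{i_l}}(x+v_l+z_l)\,\rd x .
\]
They are continuous in $z$. Given $R>0$, only finitely many of them are not identically zero on $|z|\le R$, and we collect these in a vector $\mathbf I(z)$.

In $I_{\mathbf i,\mathbf v}(gz)$, substitute $x=gx'$ and decompose each $g^{-1}E_{i_l}$ into translates $E_{j_l}+u_l$. This gives $\rho^n$ times a finite sum of terms $I_{\mathbf j,\mathbf v'}(z)$, where $v_l'=g^{-1}v_l-u_l+u_0\in\Lambda$. Therefore
\begin{equation}\label{e:Sys}
\mathbf I(gz)=\mathcal A\,\mathbf I(z),\qquad|z|\le R .
\end{equation}
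The matrix $\mathcal A$ is rational, because $\rho^{-n}$ is the index of $g^{-1}\Lambda$ in $\Lambda$.

Now $|E|-c_E(g^kz)$ is a component of $\mathcal A^k\mathbf I(z)$. By the Jordan decomposition, for large $k$ the sequence $c_E(g^kz)$ is a finite sum of terms $\lambda^kk^j$. Their coefficients are linear combinations, over the algebraic numbers, of $|E|$ and the components of $\mathbf I(z)$. By $(R_d)$ the sequence is $O(\rho^{k\beta})$. So the terms with $|\lambda|>\rho^\beta$ are absent, as are those with $|\lambda|=\rho^\beta$ and $j>0$. Hence
\begin{equation}\label{e:Exp}
c_E(g^kz)=\sum_{|\lambda|=\rho^\beta}\lambda^kP_\lambda(z)+o(\rho^{k\beta}),\qquad k\to\infty,
\end{equation}
uniformly for $|z|\le R$, with $P_\lambda$ continuous. These coefficients are unique, so $P_\lambda(gz)=\lambda P_\lambda(z)$, and we use this relation to extend $P_\lambda$ to $\R^m$. Then \eqref{e:Exp} says that $c_E(z)=\sum_\lambda P_\lambda(z)+o(|z|^\beta)$ as $z\to0$. We may take
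\[
H_E(t,z):=\re^{\beta t}\sum_\lambda P_\lambda(\re^{-t}z),
\]
which is almost periodic by Lemma \ref{l:AP} applied to $P_\lambda(z)/|z|^\beta$.
\end{proof}

\subsection{Oscillation of the coefficient}

The rationality of the system \eqref{e:Sys} rules out a formula with a constant coefficient.

\begin{theorem}[Oscillation]\label{t:Oscil}
Let $\Omega$ be refinable and non-degenerate, with irrational dimension $d$, and let $f(t)=t(1-t)$. Then there is a set $\Gamma$, consisting of one ball or two disjoint balls, for which $A_f$ is not constant.
\end{theorem}
\begin{proof}
Suppose not, and take $p=2$. For such $\Gamma$ we have $|\widehat\chi_\Gamma(w)|^2\le C(1+|w|)^{-n-1}$, and $\beta<1$. So \eqref{e:Var} and dominated convergence give
\[
A_f(t)=(2\pi)^{-2n}\int H_\Omega(t,w)\,|\widehat\chi_\Gamma(w)|^2\,\rd w .
\]
Fix $t$ and let $F:=H_\Omega(t,\cdot)-H_\Omega(0,\cdot)$, an even function. Let $B$ be a ball of radius $\delta$. For $\Gamma=B\cup(B+u)$ with $|u|>2\delta$, we have $|\widehat\chi_\Gamma(w)|^2=2(1+\cos u\cdot w)|\widehat\chi_B(w)|^2$. So our assumption implies that the Fourier transform of $F|\widehat\chi_B|^2/|B|^2$ is supported in $|u|\le2\delta$. Letting $\delta\to0$, we see that $\widehat F$ is supported at the origin, so $F$ is a polynomial. Since $|F(w)|\le C|w|^\beta$, it vanishes. Thus $H_\Omega$ is independent of $t$, and Definition \ref{d:Adm} gives, for each $N\in\N$,
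\begin{equation}\label{e:Hom}
c_\Omega(Ny)=N^\beta c_\Omega(y)+o(|y|^\beta),\qquad y\to0 .
\end{equation}

Let $\mathcal V$ be the span, over the algebraic numbers, of the overlaps $|E_i\cap(E_j+u)|$, $u\in\Lambda$. Only finitely many overlaps are non-zero, so $\mathcal V$ is finite-dimensional. For $v\in\Lambda$ the components of $\mathbf I(v)$ are such overlaps. Taking $R\ge|v|$ in the proof of Theorem \ref{t:Ref}, we conclude that $P_\lambda(v)\in\mathcal V$.

Fix $v\in\Lambda\setminus\{0\}$. By non-degeneracy and \eqref{e:Exp}, $P_\lambda(v)\ne0$ for some $\lambda$. By \eqref{e:Hom} with $y=g^kv$, we have $N^\beta P_\lambda(v)=P_\lambda(Nv)\in\mathcal V$ for all $N\in\N$. Replacing $N$ by its powers, we find that the powers of $N^\beta$ span a finite-dimensional space. So $N^\beta$ is algebraic for every $N$. But by the six exponentials theorem \cite[Chap.~II]{Lang}, the numbers $2^\beta$, $3^\beta$ and $5^\beta$ can all be algebraic only if $\beta$ is rational.
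\end{proof}

\subsection{Self-similar boundaries with arbitrary contraction factors}\label{s:Ren}

For unrelated contraction factors there is no lattice, and we mesh the boundary instead. Let $F$ be the attractor of finitely many contracting similarities $s_i$, with linear parts $g_i=\rho_iA_i$, where $\sum_i\rho_i^d=1$ and $n-1<d<n$. Let $O$ be a bounded open set meeting $F$, such that the $s_i(O)$ are disjoint subsets of $O$. Let $G$ be the closed group generated by the $g_i$.

\begin{definition}[Self-similar boundary]\label{d:SSB}
A bounded open set $E$ has \emph{self-similar boundary} if there are an open set $U\subset O$ and finitely many similarities $S_l$ such that
\[
O\cap\partial U\subset F,\qquad U\cap s_i(O)=s_i(U),\qquad\partial E\subset\bigcup_lS_l(F),\qquad E\cap S_l(O)=S_l(U),
\]
and the sets $S_l(O)$ are disjoint.
\end{definition}

\begin{theorem}[Admissibility for self-similar boundaries]\label{t:SSB}
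A set $E$ with self-similar boundary satisfies $(M_d)$ and is admissible. If $G$ contains the dilation by $\re^{-\ell}$, where $\ell>0$, we may take $\cM_E=(2\pi/\ell)\Z$. If $G$ contains all dilations, we may take $\cM_E=\{0\}$.
\end{theorem}
\begin{proof}
The set $F$ is covered by $O(r^{-d})$ balls of radius $r$, which gives $(M_d)$. There is now a single canonical interaction,
\[
I(z):=|\{x\in U:\ \dist(x,O^c)>|z|,\ x+z_j\notin U\text{ for some }j\}| .
\]
Every point counted lies within $|z|$ of $F$, so $I(z)\le C|z|^\beta$, and $I(z)=0$ for large $|z|$. The points with $\dist(x,s_i(O)^c)>|z|$ contribute exactly $\rho_i^nI(g_i^{-1}z)$. Any other point counted lies within $|z|$ of both $s_i(F)$ and $s_i(O)^c$, for some $i$. By Lemma \ref{l:Exc} such points have measure $O(|z|^{\beta+\eta})$, with $\eta>0$. The same argument applies to $E$. So, with $G_l$ the linear part of $S_l$,
\begin{equation}\label{e:Ren}
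I(z)=\sum_i\rho_i^nI(g_i^{-1}z)+O(|z|^{\beta+\eta}),\qquad
c_E(z)=\sum_l|\det G_l|\,I(G_l^{-1}z)+O(|z|^{\beta+\eta}).
\end{equation}
Lemma \ref{l:Exc} also gives $|I(z)-I(z')|\le C|z-z'|^\beta+C\max(|z|,|z'|)^{\beta+\eta}$ for small $z,z'$. Put $Y(z):=I(z)/|z|^\beta$. By the Arzel\`a--Ascoli argument, every sequence $Y(\delta_k\,\cdot)$ with $\delta_k\to0$ has a subsequence converging locally uniformly on $\R^m\setminus\{0\}$ to a continuous function.

With $p_i:=\rho_i^d$, the first relation in \eqref{e:Ren} reads $Y=\sum_ip_i\,Y\circ g_i^{-1}+e$. Here $e$ is integrable for the similarity-invariant measure $\rd\mu:=|z|^{-m}\rd z$. Since $\sum_ip_i=1$,
\[
\sum_ip_i\,(Y\circ g_i^{-1}-Y)^2=\sum_ip_i\,Y^2\circ g_i^{-1}-Y^2+2Ye .
\]
Over $|z|\ge\delta$, the first two terms on the right together have a non-positive integral. Hence $Y\circ g_i^{-1}-Y\in L^2(\mu)$ for each $i$, and so every limit of the $Y(\delta_k\,\cdot)$ is $G$-invariant. The same holds for every subsequential limit $Y_\infty$ of the functions $Y\circ g_1^k$, because limits of powers of $A_1$ normalise $G$.

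Let $\phi$ be continuous and $G$-invariant. Multiply the equation for $Y$ by $\phi$, integrate over $|z|\ge\rho_1^k$, change variables by $g_1^k$, and let $k\to\infty$ along the subsequence. This gives
\[
\sum_ip_i\int_{1\le|z|<1/\rho_i}Y_\infty\,\phi\,\rd\mu=\int e\,\phi\,\rd\mu .
\]
Taking for $\phi$ the difference of two such limits shows that they coincide. So the whole sequence $Y\circ g_1^k$ converges, and $Y(z)-Y_\infty(z)\to0$ as $z\to0$. By \eqref{e:Ren} we may take
\[
H_E(t,z):=\sum_l|\det G_l|\,|G_l^{-1}z|^\beta\,Y_\infty(\re^{-t}G_l^{-1}z).
\]
This is almost periodic by Lemma \ref{l:AP}, and has period $\ell$ whenever $G$ contains the dilation by $\re^{-\ell}$.
\end{proof}

\section{Examples}\label{s:Ex}

We identify $\R^2$ with $\mathbb C$ and write $\omega:=\re^{\ri\pi/3}$.

\subsection{Fudgeflake and Gosper Island}

We use the IFS given in \cite[\S5]{BHG}. The common linear part $g$ of the maps satisfies $g^{-1}=1+\bar\omega$ for the Fudgeflake and $g^{-1}=2+\bar\omega$ for the Gosper Island. In each case the vectors $g^{-1}s_i(0)$ lie in a triangular lattice, and $g^{-1}$ maps this lattice into itself. So both sets are refinable, with $J=1$.

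Each boundary is a finite union of self-similar arcs satisfying the open set condition, of dimension $\log4/\log3$ and $\log9/\log7$ respectively \cite{Rid}. So $(M_d)$ holds, and the boundary contains at least $cr^{-d}$ points that are $r$-separated. At every level the mesh extends to a lattice tiling of the plane, and each boundary point touches a tile inside the set and a tile outside it. Both sets are invariant under rotation through $2\pi/3$, so they are non-degenerate by Lemma \ref{l:Nondeg}.

\subsection{Koch Snowflake}

Let $E_1$ be the Koch Snowflake of \cite[\S5]{BHG}, with diameter $\sqrt3$, and let $E_2:=3^{-1/2}\re^{\ri\pi/6}E_1$. Its IFS gives
\[
3E_2=E_1\cup\bigcup_{j=0}^5(E_2+\omega^j),\qquad 3E_1=3E_2\cup\bigcup_{j=0}^5\big(E_1+(1+\omega)\omega^j\big).
\]
So $E_1$ is refinable, with $g=1/3$ and $\Lambda=\Z[\omega]$. It is also the case $\epsilon=1/3$ of the following family.

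\subsection{Non-lattice snowflakes}

Let $0<\epsilon\le1/3$ and $\rho:=(1-\epsilon)/2$. Let $s_1,\dots,s_4$ be the orientation-preserving similarities taking $[0,1]$ to the successive segments of the path through
\[
0,\qquad\rho,\qquad\rho+\epsilon\omega,\qquad1-\rho,\qquad1 .
\]
The attractor $F$ is an arc of dimension $d>1$, where $2\rho^d+2\epsilon^d=1$. Let $O$ be the open rhombus with diagonal $[0,1]$ and angles $\pi/3$ at $0$ and $1$. The sets $s_i(O)$ lie in $O$ and in four disjoint vertical strips. Let $U$ be the part of $O$ on the lower side of $F$. Placing three copies of $F$ outwards on the sides of an equilateral triangle, we obtain a snowflake whose interior satisfies Definition \ref{d:SSB}.

Each image of $O$ in the mesh contains discs of comparable size on both sides of the curve, so Lemma \ref{l:Nondeg} gives non-degeneracy. The group $G$ contains the dilations by $\rho$ and $\epsilon^6$. Hence it contains all dilations if $\log\rho/\log\epsilon$ is irrational, which we call the non-lattice case.

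Combining these facts with Theorems \ref{t:Main}, \ref{t:Ref}, \ref{t:Oscil} and \ref{t:SSB} gives the following.

\begin{corollary}[Entanglement entropy for the examples]
Let $\Omega$ be any of the sets in this section, with boundary dimension $d$. Let $f\in\cF_\alpha$ for some $\alpha>0$, with $f(t)\ge c\,t(1-t)$ and $c>0$. This includes the R\'enyi entropies of all finite positive orders. Then
\[
\tr f(T_L)=\big(A_f(\log L)+o(1)\big)\times\begin{cases}L^d,&\Gamma\text{ a bounded Lipschitz domain},\\ L^d\log L,&\Gamma\text{ similar to }\Omega,\end{cases}
\]
where $A_f$ is almost periodic and $\inf A_f>0$. The function $A_f$ has period $\log3$ for the Koch Snowflake, and is constant for the non-lattice snowflakes. For each of the Fudgeflake, the Gosper Island and the Koch Snowflake there is a smooth $\Gamma$ for which the particle number variance, divided by $L^d$, has no limit.
\end{corollary}

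\appendix
\section{Geometrical lemmas}\label{a:Geo}

In this appendix $\beta:=n-d$. The first lemma is a form of the relative isoperimetric inequality.

\begin{lemma}\label{l:Osc}
Suppose that $E$ satisfies $(R_d)$ and $d/n<\alpha\le1$, or that $E$ satisfies $(M_d)$ and $0<\alpha\le1$. Then $\int\theta_E(x,r)^\alpha\,\rd x\le Cr^\beta(1+r)^n$ for all $r>0$.
\end{lemma}
\begin{proof}
The integrand is at most $1$ and vanishes unless $\dist(x,\partial E)<r$. This settles the case $r\ge1$ and the case $(M_d)$.

Otherwise, for dyadic $\theta\le1/4$, let $X_\theta:=\{x:\theta<\theta_E(x,r)\le2\theta\}$. There is $c_n>0$ such that $|B(y,s)\cap B(x,r)|\ge c_n|B(y,s)|$ whenever $y\in B(x,r)$ and $s\le2r$. Put $s:=r\min(2,(4\theta/c_n)^{1/n})$. For $x\in X_\theta$, let $Z$ be the smaller of $B(x,r)\cap E$ and $B(x,r)\setminus E$. By the choice of $s$, for each $y\in Z$ a fixed proportion of $B(y,s)$ lies in $B(x,r)\setminus Z$. Hence
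\[
s^{-n}\int_{B(x,r)}\int_{B(y,s)}|\chi_E(y)-\chi_E(y')|\,\rd y'\,\rd y\ge c\,\theta r^n .
\]
Integrating over $x\in X_\theta$ and using $(R_d)$ gives $\theta|X_\theta|\le Cs^\beta$, so that $|X_\theta|\le Cr^\beta\theta^{-d/n}$. Now sum $\theta^\alpha|X_\theta|$ over dyadic $\theta$.
\end{proof}

The next estimate is standard (cf.\ \cite{Gat}).

\begin{lemma}\label{l:Exc}
With $F$ and $O$ as in \S\ref{s:Ren}, there is $\eta>0$ such that
\[
|\{x:\dist(x,F)\le r,\ \dist(x,O^c)\le r\}|\le Cr^{\beta+\eta},\qquad0<r\le1 .
\]
\end{lemma}
\begin{proof}
Since $F$ meets $O$, after passing to an iterate of the IFS we may assume that $\delta:=\dist(s_1(F),O^c)>0$. For small $r$, consider the mesh of $F$ formed by the pieces $s_{\mathbf m}(F)$, where $\mathbf m$ runs over the minimal words with contraction factor $\rho_{\mathbf m}\le Kr$. Here $K$ is fixed so large that $\rho_{\mathbf m}>2r/\delta$ for all these words.

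If $\mathbf m=(\mathbf m',1,\mathbf m'')$, then $s_{\mathbf m}(F)$ is at distance at least $\rho_{\mathbf m'}\delta>2r$ from the complement of $s_{\mathbf m'}(O)\subset O$. So the set in question lies within $r$ of the pieces whose words avoid the letter $1$. There are $O(r^{-d'})$ of these, where $d'<d$ solves $\sum_{i\ne1}\rho_i^{d'}=1$. Take $\eta=d-d'$.
\end{proof}

\begin{lemma}\label{l:Nondeg}
Let $E\subset\R^2$ satisfy $(R_d)$ and be invariant under a rotation through $2\pi/3$. Suppose that for all small $r$ there are at least $cr^{-d}$ disjoint discs of radius $r$, each containing a disc of radius $cr$ in $E$ and another in its complement. Then $E$ is non-degenerate.
\end{lemma}
\begin{proof}
The discs give $\int_{|y|\le2r}c_E(y)\,\rd y\ge cr^{4-d}$, so that $\sup_{|y'|\le r}c_E(y')\ge c_1r^\beta$ for small $r$. Let $K\ge1$ and let $y$ be small. Every $y'$ with $|y'|\le K|y|$ lies within $|y|$ of a sum of at most $CK$ vectors, each equal to $\pm y$ or one of its rotations through $\pm2\pi/3$. Since $c_E$ is even, subadditive and invariant under these rotations,
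\[
c_1K^\beta|y|^\beta\le CK\,c_E(y)+C|y|^\beta .
\]
The claim follows on fixing $K$ large.
\end{proof}

\end{document}
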